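\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\renewcommand\AA{\mathbb{A}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\TT{\mathbb{T}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cU{\mathcal{U}}
\newcommand\fo{\mathfrak{o}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fm{\mathfrak{m}}
\newcommand\x{\mathbf{x}}
\newcommand\ba{\mathbf{a}}
\newcommand\bt{\mathbf{t}}
\newcommand\bN{\mathbf{N}}
\newcommand\ve{\varepsilon}
\renewcommand\d{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Br}{Br}
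\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{Norms in linear subspaces, and points of small degree on fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an incomplete norm form of degree $n$ in $m$ variables over a number field $k$, and suppose that $m>2n/3$. For every finite extension $K/k$ we prove that the Brauer--Manin obstruction controls the Hasse principle and weak approximation for
\[F(\bt)=\bN_{K/k}(\x)\neq 0.\]
We also prove that the fibration method works for closed points of degree $d$, on any rationally connected fibration of rank $n$ over $\PP^1_k$, as soon as $d+1>2n/3$. Both results come from an estimate for bilinear forms.
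\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $Z$ be a smooth, geometrically irreducible variety over a number field $k$, and let $Z^c$ be a smooth projective model of $Z$. The Brauer--Manin set lies between the rational points and the ad\`elic points,
\[
Z^c(k)\subseteq Z^c(\AA_k)^{\Br}\subseteq \prod_v Z^c(k_v).
\]
We shall say that $Z$ has property (BM) if the first of these sets is dense in the second, so that the Brauer--Manin obstruction accounts for all failures of the Hasse principle and weak approximation. The property is a stable birational invariant. Colliot-Th\'el\`ene \cite{CT} has conjectured that it holds for every rationally connected variety.

Our first concern is with the varieties
\begin{equation}\label{eq:main}
F(t_1,\ldots,t_m)=\bN_{K/k}(\x)\neq 0,
\end{equation}
in which $\bN_{K/k}$ is a full norm form for a finite extension $K/k$, and $F$ is a decomposable form. Thus $F$ has coefficients in $k$ and is a product of linear forms over $\bar k$. We write $\rank F$ for the dimension of the space that these linear forms span. The basic examples are the incomplete norm forms
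\begin{equation}\label{eq:inf}
F(\bt)=N_{E/k}(t_1\omega_1+\cdots+t_m\omega_m),
\end{equation}
where $E/k$ is a field extension of degree $n$ and $\omega_1,\ldots,\omega_m\in E$ are linearly independent over $k$. These have degree $n$ and rank $m$.

What is known about \eqref{eq:main} depends on the linear factors of $F$. If the distinct factors are linearly independent then, up to an affine space, we have a torsor under a torus, and (BM) is a theorem of Sansuc \cite{San}. If they are dependent but defined over $k$, one can use additive methods. This approach began with Heath-Brown and Skorobogatov \cite{HBS}, and Schindler and Skorobogatov \cite{SS} extended it to several variables. Over $\QQ$, Browning and Matthiesen \cite{BM} have dealt with any number of rational factors (see also Skorobogatov \cite{Sk}).

Irrational factors are more troublesome, and attention has centred on the equation $P(t)=\bN_{K/\QQ}(\x)$ with a polynomial $P$ in one variable. Irreducible quadratic polynomials were treated by Browning and Heath-Brown \cite{BHB} and by Derenthal, Smeets and Wei \cite{DSW}. Irving \cite{Irv}, Shute \cite{Shu}, and Achenjang and Woo \cite{AW} allow certain polynomials of higher degree, at the price of restrictions on $K$.

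In many variables the closest work is that of Maynard \cite{May}, on prime values of \eqref{eq:inf} in the case $k=\QQ$, $E=\QQ(\omega)$ and $\omega_i=\omega^{i-1}$. He obtains an asymptotic formula for $m\ge 3n/4$, and a lower bound for $m\ge 15n/22$ when $\omega^n\in\ZZ$. His Type II estimate has a non-empty range precisely when $m>2n/3$, and it could presumably be applied to \eqref{eq:main} for his particular forms. However we know of no earlier proof of (BM) which covers arbitrary $K$ and a form \eqref{eq:inf} with $n\ge4$ and $2\le m<n$. We shall reach the threshold $2n/3$ with no hypothesis on $k$, $K$, $E$ or the $\omega_i$.

\begin{theorem}\label{th:1}
Let $F\in k[t_1,\ldots,t_m]$ be a non-constant decomposable form. Suppose that
\[3\rank F_0>2\deg F_0\]
for every non-constant square-free factor $F_0\in k[t_1,\ldots,t_m]$ of $F$. Then every torsor under a $k$-torus over the open set $\{F\neq0\}\subset\AA^m_k$ has property {\rm (BM)}. In particular \eqref{eq:main} has property {\rm (BM)} for every finite extension $K/k$.
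\end{theorem}

For the forms \eqref{eq:inf} the hypothesis holds whenever $3m>2n$. The same inequality suffices for a product of $n\ge m$ linear forms, any $m$ of which are independent, however the Galois group permutes them. We can also handle inhomogeneous equations. If $\omega_0,\ldots,\omega_m\in E$ are linearly independent and $3m\ge 2n$, then the theorem applies to $t_0N_{E/k}(t_0\omega_0+\cdots+t_m\omega_m)$, and shows that
\[N_{E/k}(\omega_0+t_1\omega_1+\cdots+t_m\omega_m)=\bN_{K/k}(\x)\ne0\]
has property (BM). An example is $2t_1^3+4t_2^3-6t_1t_2+1=\bN_{K/\QQ}(\x)\neq0$.

Our second result concerns general fibrations. Let $Z$ be smooth, projective and geometrically irreducible, and let $f:Z\to\PP^1_k$ be a dominant morphism whose geometric generic fibre is rationally connected. A fibre is said to be split if it contains a non-empty geometrically integral open subscheme. The rank of $f$ is the total degree of the closed points whose fibres are not split. One expects (BM) to pass from the smooth fibres to $Z$. This is known when the rank is at most $2$, by Harpaz, Wei and Wittenberg \cite{HWW}. In higher rank the results in the literature need hypotheses on the non-split fibres or on their fields of definition (see \cite{AW,BS,HWW,HW16}).

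For zero-cycles, on the other hand, Harpaz and Wittenberg \cite{HW16} have made the fibration method work in complete generality. The closed points that they use are produced by a form of Salberger's device \cite{Sal,CSS}. This prescribes the values of a polynomial of degree $d$ at the bad points, and so needs $d\ge n-1$ if $f$ has rank $n$. For conic bundles one can lower the degree to about $n/2$ by geometric means (Colliot-Th\'el\`ene and Coray \cite{CC}). We know of no previous reduction of the bound $n-1$ which is valid for all fibrations, and we shall lower it by a factor $2/3$.

If $P$ is a closed point of $Z_{k_v}$ and $\cA$ is a Brauer class defined at $P$, we write $\langle\cA,P\rangle\in\QQ/\ZZ$ for the local invariant of $\cA(P)$. We extend this pairing to zero-cycles by linearity. Effective zero-cycles of degree $d$ are given the topology of $(\Sym^dZ)(k_v)$.

\begin{theorem}\label{th:2}
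Let $f:Z\to\PP^1_k$ be as above, of rank $n$, and let $d$ be a positive integer with $3(d+1)>2n$. Assume that the fibre $Z_c$ has property {\rm (BM)} over $k(c)$ for all but finitely many closed points $c$ of degree $d$. For each place $v$ of $k$ let $z_v$ be an effective zero-cycle of degree $d$ on $Z_{k_v}$, and suppose that
\[\sum_v\langle\cA,z_v\rangle=0\quad\mbox{for all }\cA\in\Br Z.\]
Then, for any finite set $S$ of places, there is a closed point of degree $d$ on $Z$ which is as close as we please to $z_v$ for every $v\in S$.
\end{theorem}

Thus the fibration method works for quadratic points in rank $4$, and for quartic points in rank $7$. If $P(t)$ is any polynomial with $n$ distinct roots, the theorem applies to $P(t)=\bN_{K/k}(\x)$ for every $K$ and every $d\ge 2n/3$. We should stress that for $d=1$ it only recovers the case of rank at most $2$.

Both theorems will be deduced from a result about norms in linear subspaces. Let $E=E_1\times\cdots\times E_s$ be a product of number fields. For $I\subseteq\{1,\ldots,s\}$ we put $E_I=\prod_{i\in I}E_i$, which we view as a subspace of $E$, and we write $\pr_I$ for the projection onto it. We call a $\QQ$-subspace $V\subseteq E$ \emph{large} if
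\begin{equation}\label{eq:large}
3\dim \pr_I V>2\dim E_I\quad\mbox{for every non-empty } I.
\end{equation}
When $E$ is a $k$-algebra and $V$ is a $k$-subspace, we may equally well take the dimensions over $k$. Let $L_i/E_i$ be field extensions of finite degrees $l_i$, let $L=\prod L_i$, and write $N=N_{L/E}$ for the componentwise norm. For $X>0$ and $\xi\in L\otimes\RR$ we put
\[X*\xi=(X^{1/l_1}\xi_1,\ldots,X^{1/l_s}\xi_s),\]
so that $N(X*\xi)=XN(\xi)$.

\begin{theorem}\label{th:3}
Let $V\subseteq E$ be large. There is a finite set of primes $S_0$ such that the following holds for every finite set of primes $S\supseteq S_0$. For each $\nu\in S\cup\{\infty\}$ let $\xi^{(\nu)}\in(L\otimes\QQ_\nu)^\times$ satisfy $N(\xi^{(\nu)})\in V\otimes\QQ_\nu$, and let $\cU_\nu$ be a neighbourhood of $\xi^{(\nu)}$. Then for all sufficiently large real $X$ there exists $\xi\in L^\times$ with
\[N(\xi)\in V,\qquad \xi\in X*\cU_\infty,\qquad \xi\in\cU_p\quad(p\in S),\]
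and such that, for each $i$, the part of the ideal $(\xi_i)$ coprime to $S$ is a product of two prime ideals of degree one.
\end{theorem}

Let us describe the proof. We look for $\xi$ in the shape of a product $\eta\zeta$ whose factors have prescribed sizes. This device for turning a question about norms into one about a bilinear form is due to Browning and Heath-Brown \cite{BHB}. In our case it produces a sum
\[\mathcal{N}=\sum_{xy\in V}\alpha(x)\beta(y),\]
in which $x=N(\eta)$ and $y=N(\zeta)$. We detect the condition $xy\in V$ by an integral, and write $\mathcal{N}=\mathcal{M}+\mathcal{E}$ for the division into major and minor arcs. To estimate $\mathcal{E}$ we apply Cauchy's inequality in $y$, keeping the integral inside the square. The kernel which results is non-negative, and this allows us to replace $\alpha$ by a smooth weight.

It then remains to show that the lattices $\{x:xy\in V\}$ are seldom skew, in a mean square sense. Maynard \cite{May} overcame the corresponding difficulty by an iterative argument, together with explicit calculations in a power basis. For an arbitrary subspace no such calculations are available, and $V$ may be very degenerate. We use instead an induction on scales, in which $x$ and $y$ are shrunk alternately. A lemma from linear algebra shows that whatever degeneracy costs us in one variable is recovered in the other.

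Theorems \ref{th:1} and \ref{th:2} are deduced in \S~\ref{s:d1} and \S~\ref{s:d2}. The counting problem is set up in \S~\ref{s:pre}. We carry out the induction in \S~\ref{s:count}, and use it to bound $\mathcal{E}$ in \S~\ref{s:bil}. The main term $\mathcal{M}$ is the subject of \S~\ref{s:M} and \S~\ref{s:ssi}.

\section{Deduction of Theorem \ref{th:1}}\label{s:d1}

We will use two known results. The first is Sansuc's theorem \cite{San} that a principal homogeneous space of a $k$-torus has property (BM). The second is the descent theorem of Harpaz and Wittenberg \cite[Corollaire 2.2]{HW20} (see also \cite[\S 1.1]{Linh}). This states that a smooth rationally connected variety has property (BM) if it carries a torsor under a $k$-torus, all of whose twists have property (BM).

Write $Y=\{F\ne0\}$ and let $Z\to Y$ be a torsor under a $k$-torus $G$. Then $Z$ is smooth and geometrically rational. Up to constants, the distinct irreducible factors of $F$ take the shape $N_{E_i/k}(\ell_i(\bt))$ for $1\le i\le s$, where $\ell_i$ is a linear form over a finite extension $E_i$ of $k$. We set $E=\prod E_i$ and let $V$ be the image of $\ell=(\ell_1,\ldots,\ell_s):k^m\to E$. Extending scalars to $\bar k$ we see that
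\[\dim_k\pr_IV=\rank\prod_{i\in I}N_{E_i/k}(\ell_i).\]
Hence $V$ is large, and so is $bV$ for every $b\in E^\times$.

Choose a finite Galois extension $L_0/k$ which splits $G$ and contains each $E_i$, and take $L_i=L_0$ for all $i$. For $b\in E^\times$ we define
\[W_b=\{(\bt,\xi)\in Y\times R_{L/k}\Gm:\ b\,\ell(\bt)=N(\xi)\}.\]
The kernel $G'$ of $N:R_{L/k}\Gm\to R_{E/k}\Gm$ is a torus, with $H^1(k,G')=E^\times/N(L^\times)$. Thus $W_1\to Y$ is a $G'$-torsor whose twists are the $W_b$.

We claim that $W_b$ satisfies the Hasse principle and weak approximation. It is the product of the affine space $\ker\ell$ with the variety defined by $N(\xi)\in bV$, and we need only consider the latter. Suppose that local points are given at all places, and apply Theorem \ref{th:3} to $bV$, with $S$ as large as we wish. We take $X=h^{l_1\cdots l_s}$, where $h$ is a large integer which is $p$-adically close to $1$ for each $p\in S$. Then $X^{-1}*\xi$ belongs to $L^\times$, has its norm in $bV$, and approximates the given points at all places above $S\cup\{\infty\}$. This proves the claim.

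We next show that $Z$ becomes constant over $W_b$. Let $G_*$ be the cocharacter lattice of $G$. Since $Y_{\bar k}$ has trivial Picard group, the class of $Z$ comes from $H^1(k,G_*\otimes\bar k[Y]^\times)$. The conjugates of the $\ell_i$ are pairwise non-proportional, so that $b\ell$ identifies $\bar k[Y]^\times$ with $\bar k[R_{E/k}\Gm]^\times$. Hence the map $\bar k[Y]^\times\to\bar k[W_b]^\times$ factors through the Galois module
\[\bar k[R_{L/k}\Gm]^\times=\bar k^\times\oplus\ZZ[\Gal(L_0/k)]^s.\]
Shapiro's lemma gives $H^1(k,G_*\otimes\ZZ[\Gal(L_0/k)])=H^1(L_0,G_*)=0$. The pull-back of $Z$ to $W_b$ therefore comes from $H^1(k,G)$, which is to say that
\[Z\times_YW_b\cong W_b\times_k Z_b\]
for some principal homogeneous space $Z_b$ of $G$. By our claim and Sansuc's theorem, this product has property (BM). Since the varieties $Z\times_YW_b$ are the twists of the $G'$-torsor $Z\times_YW_1\to Z$, Theorem \ref{th:1} follows by descent.

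\section{Deduction of Theorem \ref{th:2}}\label{s:d2}

The argument in this section follows the pattern laid down in \cite{HW16} and \cite{HWW}. We shall use Theorem \ref{th:3} only for the non-split fibres. Split fibres along which Brauer classes ramify will be dealt with by reciprocity.

We begin with the geometry. The Brauer group of the generic fibre is finite modulo $\Br k(t)$, and we choose a finite subgroup $\cB$ which maps onto this quotient. Let $\Theta$ be a finite set of closed points of $\PP^1_k$, over whose complement the fibres are smooth and geometrically irreducible, the classes in $\cB$ are defined, and the fibres above points of degree $d$ have property (BM). After adding rational points, we may suppose that $\Theta$ has a subset $\Theta_0$ of total degree $\max\{n,d+1\}$ which contains every point with non-split fibre. We choose the coordinate $t$ so that $\infty\notin\Theta$. For $\theta\in\Theta$ we also write $\theta$ for the value of $t$ in the residue field $k(\theta)$.

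According to \cite[Proposition 4.1]{HW16} there is a dense open set $C\subseteq\AA^1\setminus\Theta$ and a connected \'etale Galois cover $C'\to C$ with the following property. If $c\in C$ is a closed point above which $C'$ has a connected fibre, then $\cB$ generates $\Br Z_c$ modulo $\Br k(c)$.

By Graber, Harris and Starr \cite{GHS} the map $f$ has a section over $\bar k$. Hence each fibre $Z_\theta$ has a non-empty irreducible open subset $Y_\theta$ along which $f$ is smooth. When $\theta\notin\Theta_0$ we take $Y_\theta$ to be geometrically irreducible over $k(\theta)$. The residues of $\cB$ along $Y_\theta$ determine a connected abelian \'etale cover $Y'_\theta\to Y_\theta$. We write its group $G_\theta$ additively, and regard the residue of $\cA\in\cB$ as a character $\partial_\theta\cA$ of $G_\theta$. Let $k_\theta$ be the algebraic closure of $k(\theta)$ in the function field of $Y'_\theta$. For $\theta\notin\Theta_0$ there is a surjection $G_\theta\to\Gal(k_\theta/k(\theta))$, whose kernel we denote by $H_\theta$. We embed all the fields $k_\theta$ in a finite Galois extension $L_0$ of $k$.

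Put $Z^0=f^{-1}(\AA^1\setminus\Theta)$, and let $\cB'\subset\Br Z^0$ be the finite group generated by $\cB$ and the classes
\[\cA_{\theta,\chi}=f^*\mathrm{Cores}_{k(\theta)/k}(\chi,\theta-t),\]
where $\theta\in\Theta$ and $\chi:\Gal(L_0/k(\theta))\to\QQ/\ZZ$ is a character. If $z_v$ is an effective zero-cycle on $Z^0_{k_v}$ we write $g_v\in k_v[t]$ for the monic polynomial with divisor $f_*z_v$. The projection formula gives
\begin{equation}\label{eq:vert}
\langle\cA_{\theta,\chi},z_v\rangle=\sum_{w\mid v}\chi\big(\rec_w g_v(\theta)\big),
\end{equation}
where $w$ runs over places of $k(\theta)$ and $\rec_w$ is the local reciprocity map.

We now spread everything out over a ring of $S_1$-integers, where $S_1$ is a large finite set containing the infinite places and those that ramify in $L_0$. We may suppose that the conjugates of the various $\theta$ are integral and pairwise incongruent away from $S_1$. Let $v\notin S_1$, let $K$ be a finite extension of $k_v$, and let $\tau\in K$ lie outside $\Theta$. We say that $\tau$ \emph{meets $\theta$ with multiplicity $e$} if $e=\ord_K(\tau-\iota\theta)>0$ for some $k$-embedding $\iota:k(\theta)\to K$. The pair $(\theta,\iota)$ is then unique. In this situation we write $\mathcal{Y}(\tau)$ for the set of $P\in Z_\tau(K)$ whose reduction lies on the model of $Y_\theta$, and $\Fr(P)\in G_\theta$ for the Frobenius element of that reduction.

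\begin{lemma}\label{lem:local}
If $S_1$ is large enough then the following statements hold.
\begin{enumerate}
\item[(i)] The classes in $\cB'\cap\Br Z$ vanish on $Z(K)$.
\item[(ii)] If $\tau$ meets no point of $\Theta$ then $Z_\tau(K)$ is non-empty and $\cB$ vanishes on it. If in addition $\tau$ is integral, then $\cB'$ vanishes on it too.
\item[(iii)] If $\tau$ meets $\theta$ with multiplicity $e$ then $\inv_K\cA(P)=e\,\partial_\theta\cA(\Fr(P))$ for all $\cA\in\cB$ and $P\in\mathcal{Y}(\tau)$.
\item[(iv)] Suppose that $\tau$ meets $\theta$. If $\theta\notin\Theta_0$ then $\mathcal{Y}(\tau)$ is non-empty. If $v$ splits completely in $L_0$ then $\Fr$ takes the value $0$ on $\mathcal{Y}(\tau)$. If both conditions hold then it takes every value in $H_\theta$.
\end{enumerate}
\end{lemma}

These facts are standard. The vanishing statements hold because the ring of integers of $K$ has trivial Brauer group. Part (iii) is the functoriality of residues, with a suitable sign convention (Harari \cite[Corollaire 2.4.3]{Har}). The existence statements follow from Hensel's lemma and the Lang--Weil estimate. The latter is applied to the reductions of the good fibres, of $Y_\theta$, of a geometric component of $Y_\theta'$, and of the twists of such a component by elements of $H_\theta$.

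For $v\notin S_1$ we call an effective zero-cycle \emph{neutral} if, for each of its points $P$, the value $t(P)$ is integral and meets no point of $\Theta$. Such a cycle pairs trivially with $\cB'$, and the values $g_v(\theta)$ are units. If $S_1$ is large there are neutral cycles of every degree.

We will also need to move cycles. Any closed point $P$ of $Z_{k_v}$ can be moved slightly in $Z(k_v(P))$ so that $t(P)$ generates $k_v(P)$ and avoids any given finite set. Thus every effective cycle is close to one which lies above $C$ and has $g_v$ separable. A small enough move does not alter the pairing with a given Brauer class.

\medskip

We may assume that $S\supseteq S_1$, and that $z_v$ lies on $Z^0$ for $v\in S$. By Lemma \ref{lem:local}(i) the character $\sum_{v\in S}\langle\,\cdot\,,z_v\rangle$ of $\cB'$ vanishes on $\cB'\cap\Br Z$. We now discard the cycles $z_v$ with $v\notin S$, and enlarge $S$ in several stages, choosing a new cycle at each place that we add.

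The first stage is Harari's formal lemma. By \cite[Th\'eor\`eme 2.1.1]{Har}, any class in $\Br Z^0\setminus\Br Z$ takes a non-zero value on $Z^0(k_v)$ for infinitely many $v$. Consider those characters of $\cB'$ which, for infinitely many $v$, are given by evaluation at a point $P_v\in Z^0(k_v)$. Their common kernel lies in $\Br Z$. Hence $-\sum_{v\in S}\langle\,\cdot\,,z_v\rangle$ is a sum of such characters, which we may realise at distinct places outside $S$. We add these places to $S$, taking $z_v$ to be the sum of $P_v$ and a neutral cycle of degree $d-1$. We then have
\begin{equation}\label{eq:orth}
\sum_{v\in S}\langle\cA,z_v\rangle=0\quad\mbox{for all }\cA\in\cB'.
\end{equation}
The cycles that we add from now on will pair trivially with $\cB'$, so that \eqref{eq:orth} is preserved.

Secondly, for each $\theta\in\Theta\setminus\Theta_0$ we add a new place $v_\theta$ which splits completely in $L_0$. Here we choose $\tau\in k_{v_\theta}$ meeting $\theta$ with multiplicity $1$, and a point $P_\theta\in\mathcal{Y}(\tau)$ with $\Fr(P_\theta)=0$. We complete $P_\theta$ to a cycle of degree $d$ by adding a neutral cycle. The result pairs trivially with $\cB'$, by \eqref{eq:vert} and Lemma \ref{lem:local}(iii).

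Thirdly, we add a place with a neutral cycle for which $g_v$ is irreducible. For each conjugacy class of $\Gal(C'/C)$ we also add a place with a neutral cycle, containing a $k_v$-point above which the Frobenius element of $C'$ lies in that class. To find these places one picks a point of $C(k)$ with connected fibre, by Hilbert's irreducibility theorem, and applies the Chebotarev density theorem to this fibre.

It follows from \eqref{eq:vert} and \eqref{eq:orth} that
\begin{equation}\label{eq:rec}
\sum_{v\in S}\sum_{w\mid v}\rec_wg_v(\theta)=0\quad\mbox{in }\Gal(L_0/k(\theta))^{\rm ab}
\end{equation}
for every $\theta\in\Theta$. Hence, by Artin reciprocity, for $\theta\in\Theta_0$ there exists $b_\theta\in k(\theta)^\times$ such that $b_\theta g_v(\theta)$ is a local norm from $L_0$ at the places above each $v\in S$, while $b_\theta$ is a local norm at all other places. This remains true if we add places with neutral cycles, since units are norms in unramified extensions. We put
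\[E=\prod_{\theta\in\Theta_0}k(\theta),\qquad L=\prod_{\theta\in\Theta_0}L_0,\qquad V=\{(b_\theta g(\theta))_\theta:\ g\in k[t],\ \deg g\le d\}.\]
Then $\dim_k\pr_IV=\min\{d+1,\dim_kE_I\}$, so that $V$ is large. Moreover $g$ is determined by its image in $V$. Our last enlargement, by neutral cycles, arranges that the $b_\theta$ are $S$-units, and that the finite places of $S$ are those above a set of primes containing $S_0$. Finally we move each $z_v$ slightly, so that it lies above $C$ and has $g_v$ separable. This disturbs none of the conditions above.

Theorem \ref{th:3} now produces a polynomial $g\in k[t]$ of degree $d$, and a number $X>0$, such that $g$ is close to $g_v$ at the finite places of $S$ and $g/X$ is close to $g_v$ at the infinite places. A prime of $L_0$ of degree one, outside $S$, lies above a place of $k$ which splits completely. Thus if $v\notin S$ does not split completely in $L_0$, then $g(\theta)$ is a unit at all places above $v$, for every $\theta\in\Theta_0$. For such $v$, Lagrange interpolation shows that $g$ is integral and primitive at $v$.

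\medskip

By Krasner's lemma we have $k_v[t]/(g)\cong k_v[t]/(g_v)$ for $v\in S$, with corresponding roots close to each other. In particular $g$ is irreducible, and defines a closed point $c\in C$ with $k(c)=k(\tau)$, say. The image of the absolute Galois group of $k(c)$ in $\Gal(C'/C)$ meets every conjugacy class, and so is the whole group. Hence $\cB$ generates $\Br Z_c$ modulo constants.

We proceed to choose a point $P_u\in Z_c(k(c)_u)$ for each place $u$ of $k(c)$. For $u$ above $v\in S$ the implicit function theorem provides points for which $\sum_{u\mid v}P_u$ is close to $z_v$. Suppose then that $u$ lies above $v\notin S$. If $\tau$ meets no point of $\Theta$ at $u$ we take any point, by Lemma \ref{lem:local}(ii). If $\tau$ meets some $\theta\in\Theta_0$ then $v$ splits completely in $L_0$, since otherwise the unit $g(\iota\theta)$ would be congruent to $g(\tau)=0$. We may therefore take $P_u\in\mathcal{Y}(\tau)$ with $\Fr(P_u)=0$. If $\tau$ meets some $\theta\notin\Theta_0$, with multiplicity $e_u$, we take any $P_u\in\mathcal{Y}(\tau)$. Let $\sigma_\theta\in G_\theta$ be the sum of $e_u\Fr(P_u)$ over the places $u$ of this last type which belong to $\theta$. Then \eqref{eq:orth} and Lemma \ref{lem:local} yield
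\begin{equation}\label{eq:defect}
\sum_u\inv_u\cA(P_u)=\sum_{\theta\in\Theta\setminus\Theta_0}\partial_\theta\cA(\sigma_\theta)\quad\mbox{for all }\cA\in\cB.
\end{equation}

We claim that $\sigma_\theta\in H_\theta$. Each place $u$ that occurs in $\sigma_\theta$ induces a place $w$ of $k(\theta)$, by means of $\iota$. The image of $\Fr(P_u)$ in $\Gal(k_\theta/k(\theta))$ is $f_u\Fr_w$, where $f_u$ is the residue degree of $u$ over $w$. If $v$ splits completely in $L_0$ then $\Fr_w=0$. Otherwise $g$ is primitive at $v$, and we have
\[\sum_{u\mapsto w}e_uf_u=\ord_wg(\theta).\]
To see this one computes, in two ways, the valuation of the resultant of $g$ with the minimal polynomial of $\theta\in k(\theta)_w$ over $k_v$. It follows that the image of $\sigma_\theta$ is the sum of $\rec_wg(\theta)$ over all $w$ not above $S$. The sum over the remaining $w$ vanishes, by \eqref{eq:rec} and the positivity of $X$. Our claim therefore follows from the reciprocity law.

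At the place of $k(c)$ above $v_\theta$ which corresponds to $P_\theta$, the element $\tau$ meets $\theta$ with multiplicity $1$, and our point has trivial Frobenius element. By Lemma \ref{lem:local}(iv) we may replace it by one whose Frobenius element is $-\sigma_\theta$. In view of \eqref{eq:defect}, the new family $(P_u)$ is orthogonal to $\cB$, and hence to $\Br Z_c$. No change has been made above the original set $S$. Since $Z_c$ has property (BM) we can approximate $(P_u)$ by a point of $Z_c(k(c))$. This is the closed point required for Theorem \ref{th:2}.

\section{Preliminaries for Theorem \ref{th:3}}\label{s:pre}

From now on all dimensions are over $\QQ$, and we write $n=\dim E$ and $n_I=\dim E_I$. Implied constants may depend on the data in Theorem \ref{th:3}, and on $\ve$ when it occurs. Let $\Sigma$ be the set of the $n$ ring homomorphisms $E\to\CC$. For $x\in E_\RR=E\otimes\RR$ we put
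\[|x|=\max_{\sigma\in\Sigma}|\sigma x|,\qquad \Nm x=\prod_{\sigma\in\Sigma}|\sigma x|,\qquad \psi(x)=\exp(2\pi i\Tr x).\]
Let $\fo$ be the maximal order of $E$ and $\fo^*$ its dual for the trace form. We write $\Nm\fd$ for the index of an ideal $\fd\subseteq\fo$.

Let $U$ be the orthogonal complement of $V$ for the trace form, and put $r=\dim U$. We set $U_\ZZ=U\cap\fo^*$, and give $U_\RR$ the Haar measure for which $\TT=U_\RR/U_\ZZ$ has measure $1$. For $z\in\fo$ the integral $\int_\TT\psi(\gamma z)\d\gamma$ is $1$ if $z\in V$, and $0$ otherwise.

We first define our counting function. Let $h$ be a high power of $\prod_{p\in S}p$. On applying the operation $h^{l_1\cdots l_s}*$ to $\xi^{(p)}$ and $\cU_p$, which only rescales $X$ in the conclusion, we may assume that $\xi^{(p)}$ lies in $\fo_{L,p}=\fo_L\otimes\ZZ_p$ for all $p\in S$. Choose a positive power $M$ of $\prod_{p\in S}p$ such that the groups $\cG_p=1+M\fo_{L,p}$ satisfy $\xi^{(p)}\cG_p\subseteq\cU_p$ for $p\in S$. For $p\notin S$ we put $\xi^{(p)}=1$ and $\cG_p=\fo_{L,p}^\times$.

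Let $\mathcal{P}$ be the set of $\eta\in\fo_L$ such that, for each $i$, the part of $(\eta_i)$ coprime to $S$ is a prime ideal of degree one. If this ideal has norm $p_i$ we set $\vartheta(\eta)=\prod_i\log p_i$. Let $\mathcal{P}_1$ consist of those $\eta\in\mathcal{P}$ which lie in $\xi^{(p)}\cG_p$ for all $p\in S$, and $\mathcal{P}_2$ of those which lie in $\cG_p$ for all $p\in S$.

After another rescaling of $X$ we may assume that $|N(\xi^{(\infty)})|<1/3$. We choose smooth non-negative functions $\omega_1,\omega_2$ which are positive at $3*\xi^{(\infty)}$ and $3^{-1}*1$ respectively, and are supported in small compact neighbourhoods of these points in $(L\otimes\RR)^\times$. We define $H,T,A$ and $B$ by
\begin{equation}\label{eq:par}
X=H^{3n+1},\qquad T=H^n,\qquad A=HT,\qquad B=T^2,
\end{equation}
so that $AB=X$, and we set
\[
\alpha(x)=\sum_{\substack{\eta\in\mathcal{P}_1\\ N(\eta)=x}}\vartheta(\eta)\,\omega_1(A^{-1}*\eta),\qquad
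\beta(y)=\sum_{\substack{\zeta\in\mathcal{P}_2\\ N(\zeta)=y}}\vartheta(\zeta)\,\omega_2(B^{-1}*\zeta).
\]
These functions on $\fo$ are supported on $|x|\le A$ and $|y|\le B/2$ respectively. The value of $x$ leaves $O(1)$ possibilities for the ideal $(\eta)$, and two admissible generators of the same ideal differ by a unit lying in a fixed compact set. The same holds for $y$, and so
\begin{equation}\label{eq:sup}
\alpha(x),\ \beta(y)\ll(\log X)^s.
\end{equation}

If the supports of $\omega_1$ and $\omega_2$ are small enough, then any pair $\eta,\zeta$ which contributes to
\[\mathcal{N}=\sum_{xy\in V}\alpha(x)\beta(y)=\int_\TT\Psi(\gamma)\d\gamma,\qquad \Psi(\gamma)=\sum_{x,y\in\fo}\alpha(x)\beta(y)\psi(\gamma xy),\]
produces an element $\xi=\eta\zeta$ of the required kind. Our task is therefore to prove that $\mathcal{N}>0$.

We write $q(a)$ for the order of $a\in U/U_\ZZ$. Let $Q$ be a fixed power of $\log X$, to be chosen later. The major arcs $\mathfrak{M}\subseteq\TT$ consist of the points $a+\gamma$ with $q(a)\le Q$, $\gamma\in U_\RR$ and $|\gamma|\le Q/X$. The minor arcs $\fm$ are their complement. We then have
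\begin{equation}\label{eq:NME}
\mathcal{N}=\mathcal{M}+\mathcal{E},\qquad \mathcal{M}=\int_{\mathfrak{M}}\Psi(\gamma)\d\gamma,\qquad \mathcal{E}=\int_{\fm}\Psi(\gamma)\d\gamma.
\end{equation}
When $r=0$ there are no minor arcs, and Lemma \ref{lem:M} below proves the theorem by itself. We may therefore assume that $r\ge1$.

\medskip

In the rest of this section we draw some consequences from the hypothesis \eqref{eq:large}. Since $\dim(U\cap E_I)=n_I-\dim\pr_IV$, it says that
\begin{equation}\label{eq:kappa}
\kappa:=\max_{I\ne\emptyset}\frac{\dim(U\cap E_I)}{n_I}<\frac13.
\end{equation}
We have $\kappa>0$, and we fix $\delta$ with $0<\delta<\min\{1/3,\kappa^{-1}-3\}$. Let $u_1,\ldots,u_r$ be a basis for $U_\ZZ$. We call a set $J\subseteq\Sigma$ of size $r$ a \emph{base} if $\Delta_J=\det(\sigma u_j)_{\sigma\in J,\,j\le r}$ is non-zero.

\begin{lemma}\label{lem:base}
For any real numbers $\lambda_\sigma\ge0$ there is a base $J$ such that
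\[\sum_{\sigma\in J}\lambda_\sigma\le\kappa\sum_{\sigma\in\Sigma}\lambda_\sigma.\]
\end{lemma}

To prove this, for $\Sigma_1\subseteq\Sigma$ let $h(\Sigma_1)$ be the complex dimension of the space of vectors in $U\otimes\CC\subseteq\CC^\Sigma$ which are supported on $\Sigma_1$. Then
\[h(\Sigma_1\cup\Sigma_2)+h(\Sigma_1\cap\Sigma_2)\ge h(\Sigma_1)+h(\Sigma_2),\]
so that the non-empty sets which maximise $h(\Sigma_1)/\#\Sigma_1$ are closed under unions. The largest of them is Galois stable, and therefore corresponds to some $E_I$. Thus $h(\Sigma_1)\le\kappa\#\Sigma_1$ for every $\Sigma_1$.

Now order $\Sigma$ so that $\lambda_{\sigma_1}\ge\cdots\ge\lambda_{\sigma_n}$, and let $J$ consist of those $\sigma_j$ for which $h(\{\sigma_1,\ldots,\sigma_j\})>h(\{\sigma_1,\ldots,\sigma_{j-1}\})$. On taking a basis of $U\otimes\CC$ in echelon form we see that $J$ is a base. It contains at most $\kappa j$ of the elements $\sigma_1,\ldots,\sigma_j$, for each $j$, and the lemma follows by partial summation.

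We apply this first at infinity. Let $y\in E^\times$ with $|y|\le B$, and put
\[\Omega(y)=B^n/\Nm y\ge1.\]
Take $\lambda_\sigma=\log(B/|\sigma y|)$ in Lemma \ref{lem:base}. Since $\Delta_J\ne0$, we can replace each $\sigma\in J$ by its real or imaginary part so as to obtain $r$ independent real linear forms on $U_\RR$. Hence
\begin{equation}\label{eq:vol}
\meas\{\gamma\in U_\RR:|\gamma y|\le A^{-1}\}\ll\prod_{\sigma\in J}(A|\sigma y|)^{-1}\le X^{-r}\Omega(y)^\kappa.
\end{equation}

We turn to the finite places. For an ideal $\fd\subseteq\fo$ of finite index let
\[G(\fd)=\{a\in U/U_\ZZ:\ a\fd\subseteq\fo^*\}.\]
By Minkowski's theorem there exists $y\in\fd\cap E^\times$ with $\Nm y\ll\Nm\fd$. The order of $G(\fd)$ is at most the index $g$ of $yU_\ZZ$ in $yU\cap\fo^*$. Fix a positive integer $D$ with $D\fo^*\subseteq\fo$. Comparing the minors of these two lattices, we see that $g$ divides $D^r\Delta_J\prod_{\sigma\in J}\sigma y$ in the ring of algebraic integers, for every base $J$. For each prime $p$ we extend $\ord_p$ to $\overline{\QQ}$ and take $\lambda_\sigma=\ord_p(\sigma y)$ in Lemma \ref{lem:base}. This gives $\ord_pg\le c_p+\kappa\ord_p\Nm y$, where $c_p$ is independent of $y$ and vanishes for almost all $p$. We conclude that
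\begin{equation}\label{eq:G}
\#G(\fd)\ll(\Nm\fd)^\kappa.
\end{equation}

For a pair $\ba=(a_1,a_2)\in(U/U_\ZZ)^2$ let $q(\ba)$ be its order, and put
\[\fd(\ba)=\{y\in\fo:\ a_1y,\,a_2y\in\fo^*\}.\]
If $q(\ba)=q$ and $\fd(\ba)=\fd$, then $\fd$ is one of the $O(q^\ve)$ divisors of $q\fo$, and $\ba\in G(\fd)^2$. By \eqref{eq:G} there are $O((\Nm\fd)^{2\kappa})$ such pairs for each $\fd$, and $q\le\#G(\fd)\ll(\Nm\fd)^\kappa$. It follows that
\[\sum_{q(\ba)=q}\frac1{\Nm\fd(\ba)}\ll q^{\ve+(2\kappa-1)/\kappa}.\]
Since $\delta+2-\kappa^{-1}<-1$, we have proved the following result.

\begin{lemma}\label{lem:conv}
The series $\sum_{\ba}q(\ba)^\delta/\Nm\fd(\ba)$ converges.
\end{lemma}

Lastly we shall need to average powers of $\Omega(y)$.

\begin{lemma}\label{lem:Om}
Let $0\le\lambda<1$ be fixed. Then for any ideal $\fd\subseteq\fo$ of finite index we have
\[\sum_{\substack{y\in\fd\cap E^\times\\|y|\le B}}\Omega(y)^\lambda\ll\frac{B^n}{\Nm\fd}.\]
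\end{lemma}

The sum factorises, so we may assume that $E$ is a field. The terms with $2^j\le\Omega(y)<2^{j+1}$ generate $O(2^{-j}B^n/\Nm\fd)$ different ideals. They satisfy $2^{-j-1}B<|\sigma y|\le B$ for all $\sigma$, so that each ideal arises $O((j+1)^n)$ times, by the unit theorem. The lemma follows on summing over $j\ge0$.

\section{A general counting principle}\label{s:count}

In this section $U$ may be any subspace of $E$, with orthogonal complement $V$, and $T\ge1$ is a free parameter. We make no use of \eqref{eq:large}. For a discrete subgroup $\Lambda\subset E_\RR$ we write $\Lambda(T)=\{x\in\Lambda:|x|\le T\}$. For $y\in\fo$ we put
\[\Lambda_y=\{x\in\fo:\ xy\in V\},\]
and our goal is to estimate
\[\Phi(T)=\sum_{y\in\fo(T^2)}\big(\#\Lambda_y(T)\big)^2.\]
Let $\Phi'(T)$ be the part of this sum in which $y\notin E^\times$. We write $r_I=\dim\pr_IU$ and
\[\mu=\max_{I}\,(n_I-3r_I),\qquad \mu'=\max_{I\ne\{1,\ldots,s\}}(n_I-3r_I).\]
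The empty set is allowed in both maxima, so that $\mu\ge\mu'\ge0$.

\begin{lemma}\label{lem:count}
For any $\ve>0$ we have
\[\Phi(T)\ll T^{2n+2\mu+\ve}\qquad\mbox{and}\qquad\Phi'(T)\ll T^{2n+2\mu'+\ve}.\]
\end{lemma}

The proof has two ingredients. Suppose that $\Lambda(T)$ spans a real space of dimension at most $j$, and let $R\ge1$. The ball of radius $T$ in this space can be covered by at most $(5R)^j$ balls of radius $T/2R$. Taking differences of the points in each ball we obtain the familiar bound
\begin{equation}\label{eq:shrink}
\#\Lambda(T)\le(5R)^j\,\#\Lambda(T/R).
\end{equation}

The second ingredient is algebraic. For $\x=(x_1,x_2)\in E^2$ define $\phi_\x:U^2\to E$ by $\phi_\x(u,u')=x_1u+x_2u'$, and let $\rho(\x)$ be its rank. The elements $y\in\fo$ with $x_1y,x_2y\in V$ are those orthogonal to the image of $\phi_\x$, and so they form a lattice of rank $n-\rho(\x)$. For a subspace $W\subseteq E$ let $\rho(W)$ be the maximum of $\rho(\x)$ over $\x\in W^2$.

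\begin{lemma}\label{lem:alg}
If $y\in E^\times$ and $W$ is a subspace of $y^{-1}V$, then $\dim W\le\rho(W)+\mu$.
\end{lemma}

For $J\subseteq\{1,\ldots,s\}$ write $U_J=U\cap E_J$. We choose $\x\in W^2$ so that, for every $J$, the restriction of $\phi_\x$ to $U_J^2$ has the largest possible rank. This is possible since each of these conditions is non-empty and Zariski open. In particular the kernel $\cK$ of $\phi_\x$ has dimension $2r-\rho(W)$. Now let $J$ be the smallest set for which $\cK\subseteq U_J^2$, and let $I$ be its complement.

For any $\x'\in W^2$ we have
\[\phi_{\x'}(\cK)\subseteq\phi_\x(U_J^2),\]
since otherwise $\phi_{\x+t\x'}$ would have larger rank than $\phi_\x$ on $U_J^2$, for small rational $t\ne0$. (This observation goes back to Flanders \cite{Fla}.) Let $\cK'\subseteq E_J$ be the space spanned by the two coordinates of the elements of $\cK$. On taking $\x'=(w,0)$ and $(0,w)$ we find that $uW\subseteq\phi_\x(U_J^2)$ for all $u\in\cK'$. By the minimality of $J$, the space $\cK'$ has a non-zero projection to each factor of $E_J$, and so it contains an element $u$ which is invertible in $E_J$. Since $\dim U_J=r-r_I$ we deduce that
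\[\dim\pr_JW=\dim uW\le2\dim U_J-\dim\cK=\rho(W)-2r_I.\]
The kernel of $\pr_J$ on $W$ lies in $y^{-1}(V\cap E_I)$. However $V\cap E_I$ is the orthogonal complement of $\pr_IU$ in $E_I$, and has dimension $n_I-r_I$. Thus $\dim W\le\rho(W)+n_I-3r_I$, which proves Lemma \ref{lem:alg}.

\medskip

We now prove Lemma \ref{lem:count}, by induction on $s$. The term $y=0$ contributes $O(T^{2n})$ to $\Phi'(T)$. Any other $y\notin E^\times$ lies in $E_I$ for some non-empty proper subset $I$. For such $y$ the condition $x\in\Lambda_y$ involves only $\pr_Ix$, and is the corresponding condition for the subspace $\pr_IU$ of $E_I$. By the induction hypothesis these terms contribute $O(T^{2(n-n_I)}T^{2n_I+2\mu'+\ve})$. This establishes the bound for $\Phi'(T)$.

To handle the remaining terms we derive a contraction inequality, somewhat in the spirit of Eskin, Margulis and Mozes \cite{EMM}. Let $0<\ve<1$ and $R_0\ge2$, and put $R_{i+1}=R_i^{1/\ve}$ for $0\le i\le n$. Until further notice the implied constants depend only on $n$. Suppose that $T\ge R_{n+1}$ and $y\in\fo\cap E^\times$. The $n+2$ spaces spanned by the sets $\Lambda_y(T/R_i)$ are nested, so that two consecutive ones agree. Suppose then that $\Lambda_y(T/R_i)$ and $\Lambda_y(T/R_{i+1})$ both span $W\subseteq y^{-1}V$, and write $R=R_{i+1}$. Two applications of \eqref{eq:shrink}, followed by Lemma \ref{lem:alg}, show that
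\begin{equation}\label{eq:xstep}
\#\Lambda_y(T)\ll R_i^n\,\#\Lambda_y(T/R_i)\ll R^{n\ve+\mu+\rho(W)}\,\#\Lambda_y(T/R).
\end{equation}

We wish to pass to pairs $\x$ with $\rho(\x)=\rho(W)$. Choose a basis for $W$ from $\Lambda_y(T/R)$. Some minor of $\phi_\x$ of order $\rho(W)$ is a non-zero polynomial on $W^2$, of degree at most $n$. Hence for any $\x\in\Lambda_y(T/R)^2$ there exists $\mathbf{h}\in W^2$, whose coordinates in our basis lie in $\{0,1,\ldots,n\}$, such that $\rho(\x+\mathbf{h})=\rho(W)$. There are $O(1)$ possible $\mathbf{h}$, and so if $c=n^2+1$ we have
\[\big(\#\Lambda_y(T/R)\big)^2\ll\#\{\x\in\Lambda_y(cT/R)^2:\ \rho(\x)=\rho(W)\}.\]
In view of \eqref{eq:xstep} it follows that
\[\big(\#\Lambda_y(T)\big)^2\ll\sum_{i=1}^{n+1}R_i^{2n\ve+2\mu}\sum_{\x\in\Lambda_y(cT/R_i)^2}R_i^{2\rho(\x)}.\]

We sum this over $y$, extend the sum on the right to all $y\in\fo(T^2)$, and interchange the summations over $\x$ and $y$. For fixed $\x$ the variable $y$ runs over a lattice of rank $n-\rho(\x)$. By \eqref{eq:shrink} we may therefore reduce its range to $|y|\le(T/R_i)^2$, at the cost of a factor $O(R_i^{2n-2\rho(\x)})$. The dependence on $\rho(\x)$ now cancels. We interchange the summations once more, and use \eqref{eq:shrink} to remove the factor $c$. On including $\Phi'(T)$ we arrive at
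\[\Phi(T)\le C_1\sum_{i=1}^{n+1}R_i^{2n+2\mu+2n\ve}\,\Phi(T/R_i)+C_2T^{2n+2\mu+\ve},\]
where $C_1\ge1$ depends only on $n$, and $C_2$ is independent of $T$.

We now take $R_0=2(n+1)C_1$ and put $\Phi_0(T)=T^{-2n-2\mu-(2n+1)\ve}\Phi(T)$. Since $R_i^{-\ve}\le R_0^{-1}$ for $i\ge1$, we have
\[\Phi_0(T)\le\tfrac12\max_{1\le i\le n+1}\Phi_0(T/R_i)+C_2\]
for $T\ge R_{n+1}$. As $\Phi_0$ is bounded on $[1,R_{n+1}]$, it is bounded for all $T\ge1$. Since $\ve$ was arbitrary this completes the proof of Lemma \ref{lem:count}.

\section{Bilinear forms on a subspace}\label{s:bil}

We return to our large subspace $V$ and the parameters \eqref{eq:par}. In this section $\alpha$ and $\beta$ may be any complex-valued functions on $\fo$ of modulus at most $1$, supported on $|x|\le A$ and $|y|\le B/2$ respectively. We define $\mathcal{E}$ by \eqref{eq:NME}.

We require two non-negative Schwartz functions $w_1,w_2$ on $E_\RR$, whose Fourier transforms with respect to $\psi$ are also non-negative. We ask that $w_1(x)\ge1$ for $|x|\le1$, and that $\widehat{w}_1$ be supported on the ball of radius $1/2n$. We ask that $w_2(y)\ge1$ for $|y|\le1/2$, and that $w_2$ be supported on the unit ball. One may take each of $\widehat{w}_1$ and $w_2$ to be the convolution of a suitable even bump function with itself. By Poisson summation the kernels
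\[K_1(\gamma)=\sum_{x\in\fo}w_1(x/A)\psi(\gamma x),\qquad K_2(\gamma)=\sum_{y\in\fo}w_2(y/B)\psi(\gamma y)\]
are non-negative on $E_\RR$. Moreover $K_1(\gamma)\ll A^n$, and $K_1(\gamma)$ vanishes unless $\gamma$ is within $1/(2nA)$ of a point of $\fo^*$.

Cauchy's inequality gives
\begin{align*}
|\mathcal{E}|^2&\ll B^n\sum_{y\in\fo}w_2(y/B)\Big|\int_\fm\sum_{x\in\fo}\alpha(x)\psi(\gamma xy)\d\gamma\Big|^2\\
&=B^n\int_\fm\int_\fm\sum_{x_1,x_2\in\fo}\alpha(x_1)\overline{\alpha(x_2)}\,K_2(\gamma_1x_1-\gamma_2x_2)\d\gamma_1\d\gamma_2.
\end{align*}
Since $K_2\ge0$, the last expression can only increase if we replace $\alpha(x)$ by $w_1(x/A)$. Having done so we reassemble the square, and find that
\begin{equation}\label{eq:cauchy}
|\mathcal{E}|^2\ll B^n\sum_{y\in\fo(B)}m(y)^2,\qquad\mbox{where}\quad m(y)=\int_\fm K_1(\gamma y)\d\gamma.
\end{equation}
We shall compare the sum over $y$ with
\[Y=A^{2n}B^nX^{-2r}=H^{2n-2r}T^{4n-6r},\]
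which satisfies $B^nY=X^{2n-2r}$.

Let us call $y$ \emph{regular} if $y\in E^\times$ and $\Lambda_y(A)$ spans $y^{-1}V$. For the other values of $y$ we extend the integral in $m(y)$ to the whole of $\TT$. Using \eqref{eq:shrink} on dyadic shells we obtain
\[m(y)\le\sum_{x\in\Lambda_y}w_1(x/A)\ll\#\Lambda_y(A).\]
If $y$ is invertible but not regular this is $O(H^{n-r-1}\#\Lambda_y(T))$, by \eqref{eq:shrink} again. If $y$ is not invertible it is $O(H^n\#\Lambda_y(T))$. Now if $I$ has non-empty complement $J$ then
\[n_I-3r_I=n-3r-\big(n_J-3\dim(U\cap E_J)\big)\le n-3r-1,\]
by \eqref{eq:kappa}. Thus $\mu=n-3r$ and $\mu'\le\mu-1$. Lemma \ref{lem:count} now shows that the irregular $y$ contribute
\begin{equation}\label{eq:irr}
\ll H^{2n-2r-2}\Phi(T)+H^{2n}\Phi'(T)\ll YT^\ve\big(H^{-2}+H^{2r}T^{-2}\big)\ll YH^{-1}
\end{equation}
to the sum in \eqref{eq:cauchy}, on taking $\ve=1/n$.

Suppose next that $y$ is regular, and that $K_1(\gamma y)\ne0$ for some $\gamma\in U_\RR$. Then $|\gamma y-\lambda|\le1/(2nA)$ for some $\lambda\in\fo^*$. For $x\in\Lambda_y(A)$ we have $\Tr(\gamma yx)=0$, so that the integer $\Tr(\lambda x)$ has modulus at most $1/2$, and must vanish. Hence $\lambda$ is orthogonal to $y^{-1}V$. It follows that $\lambda=ay$ for some $a\in U$, whose class belongs to $G(y\fo)$, and that
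\[|(\gamma-a)y|\le A^{-1}.\]
Since $|\sigma y|\ge B/\Omega(y)$ for every $\sigma$, this implies that $|\gamma-a|\le\Omega(y)/X$. Thus if $\gamma$ lies on the minor arcs we must have $q(a)\Omega(y)>Q$. We may now use \eqref{eq:vol} to deduce that
\[m(y)\ll A^nX^{-r}\Omega(y)^\kappa\sum_{a\in G(y\fo)}\Big(\frac{q(a)\Omega(y)}{Q}\Big)^{\delta/2}.\]
We square this and sum over $y$, noting that $a_1,a_2\in G(y\fo)$ precisely when $y\in\fd(\ba)$, and that $q(a_1)q(a_2)\le q(\ba)^2$. The regular $y$ therefore contribute
\[\ll A^{2n}X^{-2r}Q^{-\delta}\sum_{\ba}q(\ba)^\delta\sum_{\substack{y\in\fd(\ba)\cap E^\times\\|y|\le B}}\Omega(y)^{2\kappa+\delta}\ll YQ^{-\delta}.\]
In the last step we have used Lemma \ref{lem:Om}, which applies since $2\kappa+\delta<1$, and Lemma \ref{lem:conv}. Combining this with \eqref{eq:cauchy} and \eqref{eq:irr}, we reach the following conclusion.

\begin{lemma}\label{lem:bil}
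Let $V$ be large, and let $\alpha,\beta$ be bounded by $1$ and supported on $|x|\le A$ and $|y|\le B/2$ respectively. Then
\[\mathcal{E}\ll X^{n-r}\big(Q^{-\delta/2}+H^{-1/2}\big).\]
\end{lemma}

\section{Estimation of the main term}\label{s:M}

We now revert to the functions $\alpha$ and $\beta$ of \S~\ref{s:pre}. Our tool is Mitsui's prime number theorem \cite{Mit}, in the following form. Let $K$ be a number field, let $\fa$ be a non-zero ideal, and let $C>0$ be fixed. Suppose that $R\ge2$ and that $q\le(\log R)^C$ is a positive integer. Let $\eta_0$ generate the $\fo_K$-module $\fa/q\fa$, and let $\mathcal{C}\subseteq K\otimes\RR$ be a convex set on which $|\eta|\le R$. Then
\begin{equation}\label{eq:mitsui}
\sum_{\substack{\eta\in\mathcal{C},\ \eta\equiv\eta_0\ ({\rm mod}\ q\fa)\\ \eta\fa^{-1}\ {\rm prime}}}\log\Nm(\eta\fa^{-1})=c_0\frac{\meas\mathcal{C}}{\#(\fo_K/q\fo_K)^\times}+O\Big(\frac{R^{[K:\QQ]}}{(\log R)^{C}}\Big),
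\end{equation}
where $c_0>0$ depends only on $K$ and $\fa$. For a proof in this generality see Kai \cite[\S 3.1]{Kai}. The exceptional term there is absorbed into our error term by Siegel's theorem.

We apply \eqref{eq:mitsui} to each field $L_i$. For $\mathcal{P}_1$ we take $\fa$ to be the ideal generated locally by the $i$-th components of the $\xi^{(p)}$, and for $\mathcal{P}_2$ we take the unit ideal. Each ideal has $O(1)$ generators in the regions that concern us, so that prime ideals of degree greater than one make a negligible contribution.

Let $q=q(a)\le Q$ and $|\gamma|\le Q$. The term of $\Psi(a+\gamma/X)$ which corresponds to $\eta$ and $\zeta$ carries the phase
\[\psi\big(aN(\eta\zeta)\big)\,\psi\big(\gamma N(A^{-1}*\eta)N(B^{-1}*\zeta)\big).\]
The first factor depends only on $\eta$ and $\zeta$ modulo $q$. We split $\eta$ and $\zeta$ into classes, using the modulus $Mq$ in \eqref{eq:mitsui}. The classes which occur are those met by $(\xi^{(p)})_p\,\cG$ and by $\cG$ respectively, where $\cG=\prod_p\cG_p$, and in each case they all have the same main term. We also cut the supports of $\omega_1$ and $\omega_2$ into cubes whose side is a large negative power of $\log X$. On these cubes the weights and the second factor are constant, up to an arbitrarily large negative power of $\log X$. In this way we obtain
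\[\Psi(a+\gamma/X)=c_1X^nC(a)I(\gamma)+O\big(X^n(\log X)^{-C'}\big)\]
for any fixed $C'$. Here $c_1>0$ is independent of $a$, $\gamma$ and $X$, and
\[C(a)=\int_{(\xi^{(p)})_p\,\cG}\psi\big(aN(g)\big)\d g,\qquad I(\gamma)=\iint\omega_1(\eta)\omega_2(\zeta)\psi\big(\gamma N(\eta\zeta)\big)\d\eta\d\zeta.\]
In the first integral we use the $\cG$-invariant probability measure, and the integrand is defined by reducing $g$ modulo $q$.

For large $X$ the major arcs around different points $a$ are disjoint, and their total measure is $O(Q^{2r+1}X^{-r})$. Taking $C'$ large enough, we may therefore conclude as follows.

\begin{lemma}\label{lem:M}
If $Q$ is any fixed positive power of $\log X$, then
\[\mathcal{M}=c_1X^{n-r}\big\{\mathfrak{S}(Q)\mathfrak{I}(Q)+o(1)\big\}\]
as $X\to\infty$, where
\[\mathfrak{S}(Q)=\sum_{\substack{a\in U/U_\ZZ\\ q(a)\le Q}}C(a),\qquad \mathfrak{I}(Q)=\int_{\gamma\in U_\RR,\ |\gamma|\le Q}I(\gamma)\d\gamma.\]
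\end{lemma}

\section{The singular series and integral}\label{s:ssi}

We must show that $\mathfrak{S}(Q)$ and $\mathfrak{I}(Q)$ tend to positive limits, and it is at this point that we specify $S_0$. Since $V$ has a non-zero projection to each $E_i$, it contains an element $z_0\in E^\times$. We take $S_0$ to consist of the primes which ramify in some $L_i$, together with those for which $z_0$ is not a unit of $\fo_p=\fo\otimes\ZZ_p$.

Put $\mathcal{Z}_p=N(\xi^{(p)}\cG_p)$. This is a multiple of an open subgroup of $\fo_p^\times$, and the invariant measure on $\xi^{(p)}\cG_p$ maps to the normalised additive Haar measure on $\mathcal{Z}_p$. For $p\notin S$ we have $\mathcal{Z}_p=\fo_p^\times$, since $p$ is unramified. In all cases $\mathcal{Z}_p$ contains a point $z_p$ of $V\otimes\QQ_p$, namely $N(\xi^{(p)})$ if $p\in S$, and $z_0$ otherwise.

If $a=\sum_pa_p$ is the decomposition of $a$ into primary parts then $C(a)=\prod_pC(a_p)$, and $C(a_p)$ is the mean value of $\psi(a_pz)$ over $z\in\mathcal{Z}_p$. For $p\in S$ this vanishes for all but finitely many $a_p$, because $\mathcal{Z}_p$ is compact and open. For $p\notin S$ it is a normalised Ramanujan sum, of modulus at most $1/\#(\fo/\fd(a_p,0))^\times$. Since $\fd(a,0)$ divides $q(a)\fo$, it follows that
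\[C(a)\ll\frac1{\#(\fo/\fd(a,0))^\times}\ll\frac{q(a)^\delta}{\Nm\fd(a,0)}.\]
Lemma \ref{lem:conv} now shows that $\mathfrak{S}=\sum_aC(a)$ converges absolutely. It is therefore an absolutely convergent product $\prod_p\sigma_p$, in which
\[\sigma_p=\lim_{e\to\infty}\sum_{p^ea=0}C(a)=\lim_{e\to\infty}p^{er}\,\frac{\meas\{z\in\mathcal{Z}_p:\ \Tr(u_jz)\equiv0\ ({\rm mod}\ p^e)\mbox{ for }j\le r\}}{\meas\mathcal{Z}_p}.\]
Choose $h$ so that $z_p+p^h\fo_p\subseteq\mathcal{Z}_p$. The $r$ linear congruences hold at $z_p$, and hence on a proportion at least $p^{-er}$ of this coset. Thus $\sigma_p\ge p^{-hn}>0$ for every $p$, whence $\mathfrak{S}>0$.

We turn to the singular integral. The map $(\eta,\zeta)\mapsto N(\eta\zeta)$ is a submersion on the support of $\omega_1(\eta)\omega_2(\zeta)$. Hence
\[I(\gamma)=\int_{E_\RR}\omega(z)\psi(\gamma z)\d z\]
for a smooth, non-negative function $\omega$ of compact support, which is positive at $N(\xi^{(\infty)})$. In particular $I(\gamma)$ decays rapidly. By Fourier inversion, $\mathfrak{I}=\int_{U_\RR}I(\gamma)\d\gamma$ is a positive multiple of the integral of $\omega$ over $V\otimes\RR$. Since $N(\xi^{(\infty)})\in V\otimes\RR$ we conclude that $\mathfrak{I}>0$.

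It only remains to choose $Q$. We take $Q=(\log X)^{(4s+2)/\delta}$, so that \eqref{eq:sup} and Lemma \ref{lem:bil} give $\mathcal{E}\ll X^{n-r}/\log X$. It now follows from \eqref{eq:NME} and Lemma \ref{lem:M} that
\[\mathcal{N}=\big(c_1\mathfrak{S}\mathfrak{I}+o(1)\big)X^{n-r}.\]
This is positive for all large $X$, and Theorem \ref{th:3} is proved.

\end{document}
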